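\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Neg}{\mathrm{Neg}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Sherali--Adams Refutations of $k$-Clique Require Size $n^{\Omega(k)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Sherali--Adams proof system formalizes reasoning by linear programming, and it simulates both resolution and Nullstellensatz over the reals. A basic question is whether it can beat exhaustive search at certifying that a graph has no $k$-clique. A size lower bound of $n^{\Omega(k)}$ is known for proofs with polynomially bounded coefficients. Without that restriction the question was open, even for worst-case graphs.

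We settle the worst-case question. For every $k$ between a constant and a small power of $n$, we construct a graph for which every Sherali--Adams refutation of the $k$-clique formula has $n^{\Omega(k)}$ monomials, whatever its degree and its coefficients. This is optimal up to the constant in the exponent. The bound holds even if the largest clique has size at most $\epsilon k$, for any fixed $\epsilon>0$, and even if the proof may use squares of polynomials with $n^{\Omega(1)}$ monomials each.

Our proof resembles the method by which Holden and Kalai turn sub-non-signaling strategies into non-signaling ones: lower the outliers until the marginals obey one-sided bounds, and use geometric damping to restore exact constraints without losing positivity.
\end{abstract}

\section{Introduction}

A clique is easy to exhibit, but its absence appears hard to certify. One can always inspect all $n^k$ candidates for a $k$-clique, and no known algorithm improves the exponent by more than a constant factor on all graphs. Proof complexity offers a way to explain this unconditionally. The run of an algorithm on a clique-free graph is a proof that no clique exists, so a lower bound for a proof system applies to every algorithm whose reasoning the system captures. Beyersdorff, Galesi, Lauria and Razborov~\cite{BGLR12} asked for such a lower bound in resolution, and the clique formula has since been studied in many proof systems.

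This work concerns the system that grew out of the linear programming hierarchy of Sherali and Adams~\cite{SA90}. A proof writes $-1$ as a non-negative combination of conjunctions, modulo the axioms. Its size is the number of monomials it uses.

\paragraph{The connection to non-signaling.}
Low-degree Sherali--Adams proofs are ruled out by families of local distributions that agree on their common marginals, that is, by non-signaling strategies. For many formulas a degree bound implies a size bound. For clique the general trade-off gives nothing when $k$ is small, since there is always a proof of degree $O(k)$. Moreover, a single monomial can say that the $i$th vertex of the clique lies in an arbitrary set $A_i$, for all $i$ at once. A non-signaling strategy assigns no probability to such an event.

\paragraph{The role of large coefficients.}
Sherali--Adams simulates resolution~\cite{DMR09} and is equivalent to circular resolution~\cite{AL19}. Large coefficients matter here: G\"o\"os et al.~\cite{GHJ22} showed that resolution cannot be simulated when the coefficients are written in unary. They also matter for lower bounds. Against small coefficients it suffices to find a linear functional that \emph{almost} satisfies the axioms. Large coefficients can magnify any error, so against them the axioms must hold exactly. This leaves the following question.

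\medskip
\emph{Can Sherali--Adams, with no restriction on its degree or coefficients, certify in size $n^{o(k)}$ that a graph has no $k$-clique?}

\subsection{Prior Work}

The closest result is due to de Rezende, Potechin and Risse~\cite{dRPR24}. For random graphs with clique number $D\le 2\log n$, they proved a size lower bound of $n^{\Omega(D)}$ for Sherali--Adams with polynomially bounded coefficients. Their functional satisfies the axioms up to an error of $n^{-\Omega(D)}$, which is the source of the restriction. For arbitrary coefficients, the standard reduction from hard $3$-CNF formulas gives $2^{\Omega(k)}$, which is only polynomial for $k=O(\log n)$. In that range we know of no earlier superpolynomial bound, for any family of graphs.

More is known for resolution. On random graphs, the bound $n^{\Omega(k)}$ was proved for tree-like resolution by Beyersdorff, Galesi and Lauria~\cite{BGL13}, and for regular resolution by Atserias et al.~\cite{ABR21}. Pang~\cite{Pang19} proved a bound of $\exp(\Omega(k^{1-\epsilon}))$ for general resolution when $k$ is a power of $n$. A recent preprint of Atserias~\cite{Ats26} reports a worst-case bound of $n^{\Omega(k)}$ for general resolution. For the binary encoding, there are bounds for resolution~\cite{LPRT17} and, on dense random graphs, for cutting planes~\cite{dREGJR26}. None of these lower bounds is for a system known to simulate Sherali--Adams.

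\subsection{Our Results}

Our graphs are $k$-partite, with $n$ vertices in each part.

\begin{theorem}[Informal]\label{thm:intro:main}
For every $\epsilon\in(0,1)$ there is $c>0$ such that for all sufficiently large $k\le n^c$, some graph with clique number at most $\epsilon k$ has no Sherali--Adams refutation of the $k$-clique formula with at most $n^{ck}$ monomials.
\end{theorem}

In particular, Sherali--Adams does not have refutations of size $f(k)\cdot n^{o(k)}$ for any function $f$. The formal statement, Theorem~\ref{thm:clique}, covers the unary and binary encodings alike. It also allows the proof to use squares of polynomials that have at most $n^c$ monomials each, of any degree.

We stress that our graphs are specially constructed. We do not remove the restriction on coefficients from the average-case theorem of~\cite{dRPR24}, and we do not obtain a lower bound for unrestricted sum-of-squares.

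Theorem~\ref{thm:intro:main} rests on a statement that does not mention graphs. A \emph{key} $x$ decodes a string $y\in\F_q^m$, one coordinate at a time, into an assignment $z\in\{\pm1\}^m$. A function of $y$ then becomes a function of $z$, by summing over the strings that decode to $z$.

\begin{theorem}[Informal]\label{thm:intro:exact}
For any $q^{t/6}$ non-negative functions on $\F_q^m$, there are a key and a non-trivial reweighting of $\F_q^m$ under which each of the functions becomes \emph{exactly} a sum of non-negative $O(t)$-juntas.
\end{theorem}

Approximate statements of this type are central to lower bounds for extended formulations and in communication complexity~\cite{CLRS16,GLMWZ16,KMR17}. Theorem~\ref{thm:intro:exact} has no error term, and this is what makes the coefficients irrelevant.

\section{Our Techniques}

We explain here how Theorem~\ref{thm:intro:exact} gives Theorem~\ref{thm:intro:main}, and where the ideas come from. The proof of Theorem~\ref{thm:intro:exact} is outlined in Section~\ref{sec:overview}, once the notation is in place.

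\subsection{Overview of the proof of Theorem~\ref{thm:intro:main}}

Start with a constraint system on $m=\Theta(k)$ variables that is far from satisfiable, yet has a perfect non-signaling strategy of locality $\Omega(m)$. Divide the $k$ parts of the graph into a constant number of groups. The vertices of each group describe portions of a string $y$, and the vertices of the earlier groups describe portions of a key for that string. As in~\cite{FGLSS96}, the edges check that the portions are consistent and that the decoded assignment satisfies the constraints.

A monomial is a product of one function per group, and the function of a group does not depend on the key for that group's own string. We can therefore apply Theorem~\ref{thm:intro:exact} to the groups from last to first. Each factor becomes a sum of non-negative juntas, on which the non-signaling strategy can be evaluated. This gives a functional that is positive on $1$, non-negative on every monomial of the proof, and zero on every multiple of an axiom that the proof uses.

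\subsection{Overview of related and borrowed ideas}

The plan for Theorem~\ref{thm:intro:exact} resembles an argument of Holden and Kalai~\cite{HK20}. They start with a strategy whose marginals are only bounded from above, and they need marginals that agree exactly. They first lower the outliers. They then damp the marginal on each set of provers geometrically in the size of the set. The inclusion--exclusion sum that restores exact agreement is now dominated by its first term, and is therefore non-negative. Our proof has a similar outline, though it uses none of their theorems.

The individual steps have several sources. Our bounds on marginals are a matrix form of the blockwise density of~\cite{GLMWZ16}, and the scalar Fourier form of the damping argument appears in~\cite{KMR17}. The rescaling in Lemma~\ref{lem:forster} is due to Forster~\cite{For02}. The dimension count in Step 2(b) adapts the rank method of Razborov~\cite{Raz90}, as used by Pitassi and Robere~\cite{PR17}. What we add is a duality argument that lowers the outliers of all the functions at once and leaves no remainder, and a way to use the rank method while keeping positivity.

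\section{Preliminaries}

We write $A\preceq B$ if $B-A$ is positive semidefinite, and $\|A\|$ for the operator norm.

\subsection{Clique Formulas}

Let $G$ be a $k$-partite graph with blocks $V_1,\ldots,V_k$ of size $n$. The $k$-clique formula has variables $X_v,\bar X_v$ for every vertex $v$. Its axioms are the polynomials
\[
X_v^2-X_v,\qquad X_v+\bar X_v-1,\qquad \sum_{v\in V_i}X_v-1,\qquad X_vX_{v'}\ \text{ for every non-edge }\{v,v'\}.
\]
A \emph{Sherali--Adams refutation} is an identity $-1=p_0+\sum_A p_A\cdot A$ of real polynomials, where $A$ ranges over the axioms and $p_0$ has non-negative coefficients. Its size is the total number of monomials in $p_0$ and the $p_A$.

We work with a more general notion. A \emph{transversal} is an element of $V_1\times\cdots\times V_k$. A \emph{product function} is a real function on transversals of the form $\prod_i\phi_i(v_i)$. It is \emph{void} if there is a non-edge that is contained in every transversal on which the function is non-zero.

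\begin{definition}\label{def:cert}
A \emph{rank-$s$ certificate} for $G$ is an identity of functions on transversals
\begin{equation}\label{eqn:cert}
-1=\sum_j P_j^2+\sum_j A_j,
\end{equation}
where each $P_j$ is a sum of at most $s$ product functions and each $A_j$ is a void product function. Its size is the total number of the $P_j$ and the $A_j$.
\end{definition}

Evaluate a Sherali--Adams refutation on indicator vectors of transversals. The first three kinds of axioms vanish, and each monomial becomes a $\{0,1\}$-valued product function. We thus get a rank-$1$ certificate of at most the same size. The same applies to any other encoding in which each variable is a function of one $v_i$, such as the binary encoding. A square of a polynomial with $s$ monomials is a term of rank $s$, and a monomial times the square of a linear polynomial is a term of rank $k$. Finally, every graph with no $k$-clique has a refutation of size $n^{O(k)}$, obtained by expanding $\prod_i\sum_{v\in V_i}X_v$.

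\subsection{Non-signaling Strategies}

A \emph{$d$-junta} is a function on $\{\pm1\}^m$ that depends on at most $d$ coordinates. A \emph{conical $d$-junta} is a sum of $d$-juntas whose values are positive semidefinite matrices (in the scalar case, non-negative numbers). For $K\subseteq[m]$ let $z_K=\prod_{i\in K}z_i$.

\begin{definition}
A \emph{perfect $D$-local non-signaling strategy} for a set of constraints on $\{\pm1\}^m$ is a family of distributions $p_I$ on $\{\pm1\}^I$, for $|I|\le D$, with two properties. The marginal of $p_I$ on $J\subseteq I$ is $p_J$. Every assignment in the support of $p_I$ satisfies all constraints whose variables lie in $I$.
\end{definition}

Such a strategy defines a linear functional $\pE$ on all real functions on $\{\pm1\}^m$: let $\pE[z_K]=\E_{p_K}[z_K]$ if $|K|\le D$, and $\pE[z_K]=0$ otherwise. If $f$ depends only on $I$ and $|I|\le D$, then $\pE[f]=\E_{p_I}[f]$. We apply $\pE$ to matrices entrywise.

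\begin{theorem}[\cite{Gri01,Sch08}]\label{thm:xor}
For every integer $\Delta\ge1$ there is $\delta\in(0,1)$ such that the following holds with probability $1-o(1)$ as $m\to\infty$. A system of $\Delta m$ independent, uniformly random equations $z_{i_1}z_{i_2}z_{i_3}=\pm1$ has a perfect $\delta m$-local non-signaling strategy.
\end{theorem}

\subsection{Keys and Strings}

Let $q\ge32$ be a power of $2$, and let $\mathcal X$ be the set of the $q^{32}$ polynomials over $\F_q$ of degree less than $32$. For $\xi\in\mathcal X$ and $e\in\F_q$ let $\chi(\xi,e)=(-1)^{\mathrm{Tr}(\xi(e))}$, where $\mathrm{Tr}$ is the trace to $\F_2$. For uniform $\xi$, these $q$ signs are uniform and $32$-wise independent.

A \emph{key} is an element $x\in\mathcal X^m$, and a \emph{string} is an element of $Y\triangleq\F_q^m$. We write $\chi(x,y)=(\chi(x_i,y_i))_{i\in[m]}$ and $\chi^x_K(y)=\prod_{i\in K}\chi(x_i,y_i)$. For a scalar or matrix function $f$ on $Y$, define
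\begin{equation}\label{eqn:T}
(T_xf)(z)\triangleq 2^m\sum_{y:\ \chi(x,y)=z}f(y)=\sum_{y\in Y}f(y)\prod_{i=1}^m\bigl(1+z_i\,\chi(x_i,y_i)\bigr).
\end{equation}

\begin{theorem}[Bonami; see {\cite[Theorem 9.21]{OD14}}]\label{thm:bonami}
If $P$ is a multilinear polynomial of degree at most $d$ in independent uniform signs, then $\E[P^{32}]\le 31^{16d}\,\E[P^2]^{16}$.
\end{theorem}

\subsection{Cones and Rescaling}

The dual of a cone $\cK\subseteq\R^Y$ is $\cK^*=\{h:\langle h,\rho\rangle\ge0\text{ for all }\rho\in\cK\}$. Finitely generated cones are closed under finite sums and intersections. For such cones, Farkas' lemma gives
\begin{equation}\label{eqn:farkas}
(\cK_1\cap\cdots\cap\cK_l)^*=\cK_1^*+\cdots+\cK_l^*.
\end{equation}

The next lemma is a known form of Forster's theorem~\cite{For02}; see also~\cite{DKT21}. We include a proof.

\begin{lemma}\label{lem:forster}
For every finite non-empty set $Z$ and every $u:Z\to\R^s$, there is a non-zero $\rho:Z\to\R_{\ge0}$ such that for every $y\in Z$,
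\[
\rho(y)\,u(y)u(y)^\top\preceq\frac{s}{|Z|}\sum_{y'\in Z}\rho(y')\,u(y')u(y')^\top .
\]
\end{lemma}

\begin{proof}
If some $u(y)=0$, let $\rho$ be the indicator of $y$. If a subspace of dimension $0<s'<s$ contains $u(y)$ for at least $s'|Z|/s$ points $y$, restrict to these points and use induction on $s$. Assume that neither case occurs, and consider $\Phi(A)=\sum_y\ln(u(y)^\top Au(y))$ on positive definite matrices of determinant $1$.

We claim that $\Phi$ attains its minimum. Take a sequence of such matrices whose norms tend to infinity, with eigenvalues $e^{a_1}\ge\cdots\ge e^{a_s}$. Pass to a subsequence on which the orthonormal eigenbases converge. Let $i(y)$ be the first non-zero coordinate of $u(y)$ in the limit basis, and let $n_i=|\{y:i(y)\le i\}|$. By assumption $n_i>i|Z|/s$ for $1\le i<s$. Since $\sum_ia_i=0$,
\[
\Phi(A)\ge\sum_ya_{i(y)}-O(1)=\sum_{i<s}(a_i-a_{i+1})\Bigl(n_i-\frac{i|Z|}{s}\Bigr)-O(1)\longrightarrow\infty,
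\]
which proves the claim.

At a minimizer $A$ let $\rho(y)=1/(u(y)^\top Au(y))$. Stationarity says that $\sum_y\rho(y)u(y)u(y)^\top$ is a multiple of $A^{-1}$. Taking the trace against $A$ shows that the multiple is $|Z|/s$. Each summand is $\preceq A^{-1}$ by Cauchy--Schwarz.
\end{proof}

\section{Certifying the Absence of a $k$-Clique Requires Size $n^{\Omega(k)}$}

The formal version of Theorem~\ref{thm:intro:main} is as follows.

\begin{theorem}\label{thm:clique}
For every $\epsilon\in(0,1)$ there are $c>0$ and $k_0$ such that the following holds for all integers $n,k$ with $k_0\le k\le n^c$. There is a $k$-partite graph $G$, with blocks of size $n$ and clique number at most $\epsilon k$, for which every certificate of rank at most $n^c$ has size greater than $n^{ck}$. In particular, every Sherali--Adams refutation of the $k$-clique formula of $G$ has size greater than $n^{ck}$.
\end{theorem}

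We derive it from the formal version of Theorem~\ref{thm:intro:exact}, which is proved in Section~\ref{sec:exact}.

\begin{theorem}\label{thm:exact}
There is a constant $q_0$ for which the following holds. Let $q\ge q_0$ be a power of $2$, and let $m,s,t$ be positive integers with $m,s\le q^{1/100}$ and $20t\le m$. Let $u_1,\ldots,u_S:Y\to\R^s$ be arbitrary functions, where $S\le q^{t/6}$. Then there are a key $x$ and a function $\mu:Y\to\R$ such that
\begin{enumerate}
\item $T_x\mu-\frac12$ is a conical $22t$-junta, and
\item $T_x(\mu\,u_ju_j^\top)$ is a conical $22t$-junta for every $j\in[S]$.
\end{enumerate}
\end{theorem}

\subsection{From a Constraint System to a Graph}

Set $r=\lceil4/\epsilon\rceil$, $\ell=\lceil2\log_2r\rceil$ and $w=3\ell$. Given $k$, let $m=\lceil k/(3r2^\ell)\rceil$ and $N=3\cdot2^\ell m$. For large $k$ we have $k\le rN\le2k$.

Choose $N$ constraints on $\{\pm1\}^m$, each the conjunction of $\ell$ independent random equations as in Theorem~\ref{thm:xor}. A fixed assignment satisfies the constraints independently, each with probability $2^{-\ell}$. By the Chernoff bound, it satisfies more than $2^{1-\ell}N$ of them with probability at most $e^{-m}$. Take a union bound over the assignments, and apply Theorem~\ref{thm:xor} to the $\ell N$ equations. For large $k$ we obtain a list of $N$ constraints, on at most $w$ variables each, such that
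\begin{itemize}
\item every assignment satisfies at most $2N/r^2$ of them, and
\item they have a perfect $\delta m$-local non-signaling strategy, where $\delta=\delta(\epsilon)\in(0,1)$.
\end{itemize}

Let $q$ be the largest power of $2$ with $q^{32rw}\le n$. The graph has a block $(a,C)$ for every \emph{group} $a\in[r]$ and every constraint $C$ in the list. A vertex of this block specifies, for every variable $i$ of $C$, a symbol $y^a_i\in\F_q$ and elements $x^{ab}_i\in\mathcal X$ for all $b$ with $a<b\le r$. Vertices in distinct blocks are adjacent, with two exceptions.
\begin{itemize}
\item Vertices of $(a,C)$ and $(a,C')$ are non-adjacent if they specify different data for a variable common to $C$ and $C'$.
\item For $a<b$, vertices of $(a,C)$ and $(b,C)$ are non-adjacent if the values $\chi(x_i^{ab},y_i^b)$ violate $C$.
\end{itemize}
Each block has at most $q^{32rw}\le n$ vertices. Pad it to size $n$ with isolated vertices, and delete $rN-k$ arbitrary blocks. The result is $G$.

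\begin{claim}\label{claim:omega}
Every clique of $G$ has at most $\epsilon k$ vertices.
\end{claim}

\begin{proof}
Fix a clique with at least two vertices, and let $B_a$ be the set of constraints $C$ such that the clique meets $(a,C)$. Its vertices in group $a$ are consistent, so they extend to a string $y^a$ and keys $x^{ab}$. For $a<b$, the assignment $\chi(x^{ab},y^b)$ satisfies every constraint in $B_a\cap B_b$. Hence the size of the clique is
\[
\sum_a|B_a|\le\Bigl|\bigcup_aB_a\Bigr|+\sum_{a<b}|B_a\cap B_b|\le N+\binom r2\frac{2N}{r^2}\le2N\le\frac{4k}{r}\le\epsilon k.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:clique} via Theorem~\ref{thm:exact}}

Let $t=\lfloor\delta m/30\rfloor$ and $s=\lfloor n^c\rfloor$. We have $m\le k\le n^c$, $t=\Omega_\epsilon(k)$ and $q\ge n^{1/(64rw)}$. So if $c$ is small and $k_0$ is large in terms of $\epsilon$, then $q,m,s,t$ satisfy the hypotheses of Theorem~\ref{thm:exact}, and
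\[
s\ge2,\qquad 22t+w\le\delta m,\qquad n^{ck}\le q^{t/6}.
\]
Suppose that~\eqref{eqn:cert} is a rank-$s$ certificate for $G$ of size at most $n^{ck}$.

Strings $y^1,\ldots,y^r$ and keys $x^1,\ldots,x^r$ select a transversal: in block $(a,C)$ take the vertex that agrees with $y^a$ and with $x^{ab}\triangleq x^b$ for all $b>a$. Each product function then becomes a product of $r$ factors, one per group. The $a$th factor depends only on $y^a$ and on $x^{a+1},\ldots,x^r$. Suppressing the keys, we write
\[
P_j=\sum_{i=1}^s\prod_{a=1}^ru_{j,a,i}(y^a),\qquad A_j=\prod_{a=1}^rg_{j,a}(y^a).
\]

We fix the keys in the order $a=r,r-1,\ldots,1$. Once $x^{a+1},\ldots,x^r$ are fixed, so are the vector-valued functions $u_{j,a}=(u_{j,a,i})_{i\in[s]}$ and $(1,g_{j,a},0,\ldots,0)$ on $Y$. There are at most $q^{t/6}$ of them. Apply Theorem~\ref{thm:exact} to these functions, and let $x^a$ and $\mu_a$ be the resulting key and weights.

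Let $\pE$ be the functional of the non-signaling strategy, and define
\[
L_a(g)\triangleq\pE\bigl[T_{x^a}(\mu_ag)\bigr],\qquad L\triangleq L_1\otimes\cdots\otimes L_r .
\]
Thus $L$ is a linear functional on the functions of $(y^1,\ldots,y^r)$. We evaluate it on the three kinds of terms in~\eqref{eqn:cert}.

\paragraph{The constant.} The functional $\pE$ maps conical $22t$-juntas to positive semidefinite matrices. Hence $L_a(1)\ge\frac12$ for every $a$, and $L(1)>0$.

\paragraph{The squares.} For the same reason each matrix $L_a(u_{j,a}u_{j,a}^\top)$ is positive semidefinite. By the Schur product theorem, so is their entrywise product over $a\in[r]$. The sum of its entries is $L(P_j^2)$, which is therefore non-negative.

\paragraph{The void terms.} We show that $L(A_j)=0$. This is clear if some $g_{j,a}$ is identically zero. Otherwise $A_j$ is non-zero on some selected transversal, which must contain the non-edge $\{v,v'\}$ of $A_j$. Selected vertices of the same group are adjacent. So, up to renaming, $v$ lies in a block $(a,C)$ and $v'$ lies in $(b,C)$, with $a<b$.

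Keep all the strings except $y^b$ as they are. Every $y^b$ with $g_{j,b}(y^b)\ne0$ must then select $v'$. Since $v$ agrees with the key $x^b$, the assignment $\chi(x^b,y^b)$ violates $C$ for every such $y^b$. By~\eqref{eqn:T}, the function $f=T_{x^b}(\mu_bg_{j,b})$ satisfies $f=\mathbf 1_{\neg C}\cdot f$, where $\mathbf 1_{\neg C}$ indicates that $C$ is violated.

On the other hand, $f$ is an entry of a conical $22t$-junta, so it is a sum of $22t$-juntas. Therefore $\mathbf 1_{\neg C}\cdot f$ is a sum of $(22t+w)$-juntas, each of which vanishes whenever $C$ is satisfied. The strategy is perfect, so $L_b(g_{j,b})=\pE[f]=0$, and hence $L(A_j)=0$.

\medskip
Thus $L$ is negative on the left side of~\eqref{eqn:cert} and non-negative on the right side, a contradiction. Together with Claim~\ref{claim:omega}, this proves the theorem.\qed

\section{The Proof of Theorem~\ref{thm:exact}}\label{sec:exact}

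\subsection{Overview of the proof of Theorem~\ref{thm:exact}}\label{sec:overview}

Consider the scalar case, in which we are given non-negative functions $g_j=u_j^2$. Call a non-negative function \emph{balanced} if it is supported on a subcube with $O(t)$ fixed coordinates, no point is very heavy, and every assignment to a set $K$ of free coordinates carries at most a $q^{-|K|/2}$ fraction of the mass. As in a sub-non-signaling strategy, the marginals are constrained only from above.

\begin{enumerate}
\item \textbf{Step 1.} We find a distribution $\lambda$ such that every $\lambda g_j$ is a sum of balanced pieces. We also make sure that a piece can be split again if a few more coordinates have to be fixed. Lowering the outliers of one function may create outliers for another, so we do not proceed greedily. We observe instead that each requirement on $\lambda$ defines a convex cone, and that every function in the dual cone is negative on only a tiny set. Farkas' lemma and a union bound then give $\lambda$.

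\item \textbf{Step 2.} We choose the key at random.
\begin{enumerate}
\item After a few further splits, the Fourier coefficient of every piece on a set $K$ is geometrically small in $|K|$.
\item We make the coefficients with $|K|\ge20t$ exactly zero. After multiplication by the full parity $\chi^x_{[m]}$, these conditions ask for orthogonality to a small subspace that does not depend on the key. The required correction is therefore tiny.
\item Because of the damping, the constant term still dominates the sum of all the other terms. So each corrected piece is a conical junta.
\end{enumerate}
\end{enumerate}

\paragraph{Our Parameters.} We have not optimized the constants. The restriction on $s$ is needed because Lemma~\ref{lem:forster} loses a factor of $s$, which must be absorbed by the damping of a single coordinate. Allowing $s=q^{\Omega(t)}$ would extend Theorem~\ref{thm:clique} to unrestricted sum-of-squares, and we leave this open.

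\subsection{Formal Proof of Theorem~\ref{thm:exact}}

Throughout, $q$ is larger than a suitable absolute constant, and $t\le m\le q^{1/100}$. A \emph{pattern} $\gamma$ assigns elements of $\F_q$ to a set of $|\gamma|$ coordinates, and $Y_\gamma$ is the set of strings that agree with it. Patterns and sets of coordinates are \emph{disjoint} if they share no coordinate. For $h\in\R^Y$ let $\Neg(h)=\{y:h(y)<0\}$. We add to the given functions the scalar function $u_0\equiv1$.

\paragraph{Step 1.} Fix $u\in\{u_0,\ldots,u_S\}$ for the moment. For a weight $\rho:Y\to\R_{\ge0}$ and a set $Z\subseteq Y$, let
\[
M_\rho(Z)\triangleq\sum_{y\in Z}\rho(y)\,u(y)u(y)^\top .
\]
For $|\gamma|\le2t$, call $\rho$ \emph{$\gamma$-balanced} if it is supported on $Y_\gamma$ and
\begin{align}
M_\rho(Y_\beta)&\preceq q^{-|\beta|/2}\,M_\rho(Y)&&\text{for every pattern $\beta$ disjoint from $\gamma$},\label{eqn:spread}\\
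M_\rho(\{y\})&\preceq \frac{q^{4t}}{|Y|}\,M_\rho(Y)&&\text{for every $y\in Y$}.\label{eqn:flat}
\end{align}
The $\gamma$-balanced weights form a convex cone. For each set that is the support of a $\gamma$-balanced weight, pick one such weight. Let $\cS_\gamma$ be the cone generated by these finitely many weights.

\paragraph{Step 1(a).} We first describe where a function in $\cS_\gamma^*$ can be negative.

\begin{claim}\label{claim:cover}
Let $h\in\cS_\gamma^*$. There is a family $\mathcal F$ of non-empty patterns disjoint from $\gamma$ such that
\begin{equation}\label{eqn:kraft}
\sum_{\alpha\in\mathcal F}q^{-3|\alpha|/4}\le\frac13,
\end{equation}
and such that at most $q^{-t}|Y_\gamma|$ points of $\Neg(h)\cap Y_\gamma$ lie outside $\bigcup_{\alpha\in\mathcal F}Y_\alpha$.
\end{claim}

\begin{proof}
Since $h\in\cS_\gamma^*$, no non-zero $\gamma$-balanced weight is supported inside $\Neg(h)$.

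Let $Z\subseteq\Neg(h)\cap Y_\gamma$ have size at least $q^{-t}|Y_\gamma|\ge q^{-3t}|Y|$. We claim that some pattern $\alpha$ disjoint from $\gamma$ satisfies $|Z\cap Y_\alpha|>q^{-3|\alpha|/5}|Z|$; such a pattern is necessarily non-empty. Suppose not, and let $\rho$ be the weight on $Z$ given by Lemma~\ref{lem:forster}. It satisfies~\eqref{eqn:flat} because $s/|Z|\le q^{4t}/|Y|$. For non-empty $\beta$ disjoint from $\gamma$,
\[
M_\rho(Y_\beta)\preceq\frac{s\,|Z\cap Y_\beta|}{|Z|}\,M_\rho(Y)\preceq s\,q^{-3|\beta|/5}M_\rho(Y)\preceq q^{-|\beta|/2}M_\rho(Y).
\]
So $\rho$ is $\gamma$-balanced, a contradiction.

Start with $Z=\Neg(h)\cap Y_\gamma$. While $|Z|\ge q^{-t}|Y_\gamma|$, add such a pattern $\alpha$ to $\mathcal F$ and remove $Y_\alpha$ from $Z$. A removal multiplies $|Z|$ by at most $\exp(-q^{-3|\alpha|/5})$. Counting the last removal separately, we get
\[
\sum_{\alpha\in\mathcal F}q^{-3|\alpha|/5}\le t\ln q+1\le q^{1/20}.
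\]
Hence the sum in~\eqref{eqn:kraft} is at most $q^{-3/20}\cdot q^{1/20}\le\frac13$.
\end{proof}

\paragraph{Step 1(b).} We next define the weights that can be split repeatedly into balanced ones. There are two budgets: $a$ for coordinates that the decomposition chooses to fix, and $b$ for coordinates that it will later be asked to fix. For $0\le a,b\le t$ and $|\gamma|+a+b=2t$, define by induction on $b$
\begin{align}
\cP_\gamma(a,b)&\triangleq\cS_\gamma\ \cap\bigcap_{J:\ 1\le|J|\le b}\ \sum_{\beta\in\F_q^J}\cK_{\gamma\cup\beta}(a,b-|J|),\label{eqn:P}\\
\cK_\gamma(a,b)&\triangleq\sum_{\alpha:\ 0\le|\alpha|\le a}\cP_{\gamma\cup\alpha}(a-|\alpha|,b).\label{eqn:K}
\end{align}
Here the sets $J\subseteq[m]$ and the patterns $\alpha$ are disjoint from $\gamma$. All these cones are finitely generated, and consist of non-negative functions supported on $Y_\gamma$. By~\eqref{eqn:K},
\begin{equation}\label{eqn:nested}
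\cP_\gamma(a,b)\subseteq\cK_\gamma(a,b),\qquad\text{and}\qquad\cK_{\gamma\cup\alpha}(a-|\alpha|,b)\subseteq\cK_\gamma(a,b)\ \text{ for }|\alpha|\le a .
\end{equation}

\begin{claim}\label{claim:dual}
Every $h\in\cK_\gamma(a,b)^*$ is negative on at most a $(4m)^bq^{-(a+1)/4}$ fraction of $Y_\gamma$.
\end{claim}

\begin{proof}
We use induction on $a+b$; the argument also covers $a=b=0$. Write $\eta=(4m)^bq^{-(a+1)/4}$. By~\eqref{eqn:nested}, $h\in\cP_\gamma(a,b)^*$. By~\eqref{eqn:farkas} and~\eqref{eqn:P},
\[
h=h_0+\sum_Jh_J,
\]
where $h_0\in\cS_\gamma^*$, and $h_J\in\cK_{\gamma\cup\beta}(a,b-|J|)^*$ for every $\beta\in\F_q^J$. Let $\mathcal F$ be the family that Claim~\ref{claim:cover} gives for $h_0$. Every point of $\Neg(h)\cap Y_\gamma$ is of at least one of the following three kinds. We bound the fraction of $Y_\gamma$ of each kind by $\eta/3$.

\emph{Points at which some $h_J$ is negative.} For fixed $J$, the subcubes $Y_{\gamma\cup\beta}$ partition $Y_\gamma$. By the induction hypothesis, the fraction of such points is at most
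\[
\sum_{i=1}^bm^i(4m)^{b-i}q^{-(a+1)/4}\le\eta/3.
\]

\emph{Points of $\Neg(h)\cap Y_{\gamma\cup\alpha}$ for some $\alpha\in\mathcal F$.} The function $h$ is negative on at most an $\eta q^{|\alpha|/4}$ fraction of $Y_{\gamma\cup\alpha}$. For $|\alpha|\le a$ this follows from~\eqref{eqn:nested} and the induction hypothesis. For $|\alpha|>a$ it holds because $\eta q^{|\alpha|/4}\ge1$. By~\eqref{eqn:kraft}, the fraction of such points in $Y_\gamma$ is at most
\[
\sum_{\alpha\in\mathcal F}q^{-|\alpha|}\cdot\eta q^{|\alpha|/4}\le\eta/3.
\]

\emph{Points of $\Neg(h_0)$ outside $\bigcup_{\alpha\in\mathcal F}Y_\alpha$.} Their fraction is at most $q^{-t}$. This is at most $\eta/3$, since $(a+1)/4\le t/2$.
\end{proof}

\paragraph{Step 1(c).} We now treat all the functions together. A superscript $j$ indicates a cone defined with $u=u_j$.

\begin{claim}\label{claim:lambda}
There is a probability distribution $\lambda$ on $Y$ that lies in $\cS^0_\emptyset$ and in $\cK^j_\emptyset(t,t)$ for every $j\in[S]$.
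\end{claim}

\begin{proof}
Otherwise the intersection of these cones is $\{0\}$, and its dual is all of $\R^Y$. By~\eqref{eqn:farkas}, the constant function $-1$ equals $h_0+h_1+\cdots+h_S$, with $h_0\in(\cS_\emptyset^0)^*$ and $h_j\in\cK^j_\emptyset(t,t)^*$. So the sets $\Neg(h_j)$ cover $Y$.

By Claim~\ref{claim:cover}, $\Neg(h_0)$ has density at most $q^{-t}+\frac13<\frac12$. By Claim~\ref{claim:dual}, the other sets have total density at most
\[
q^{t/6}(4m)^tq^{-(t+1)/4}\le q^{-1/4}<\tfrac12 .
\]
This is a contradiction.
\end{proof}

For every $j\in[S]$ we fix decompositions that witness $\lambda\in\cK^j_\emptyset(t,t)$. First write $\lambda=\sum_\alpha\rho_\alpha$ as in~\eqref{eqn:K}. Then, for every weight $\rho\in\cP^j_\gamma(a,b)$ obtained so far and every set $J$ in~\eqref{eqn:P}, write
\begin{equation}\label{eqn:split}
\rho=\sum_{\beta\in\F_q^J}\ \sum_{\alpha}\rho_{\beta,\alpha},\qquad\rho_{\beta,\alpha}\in\cP^j_{\gamma\cup\beta\cup\alpha}(a-|\alpha|,b-|J|),
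\end{equation}
and continue recursively. We call all these weights the \emph{pieces} of $u_j$, and we call~\eqref{eqn:split} the \emph{split of $\rho$ along $J$}. The function $u_0$ has the single piece $\lambda$, with the empty pattern. The pieces are fixed before the key is chosen.

A piece of $u_j$ is named by a sequence $(\alpha_0,\beta_1,\alpha_1,\ldots,\beta_l,\alpha_l)$ of patterns of total size at most $2t$, in which the $\beta_i$ are non-empty. To encode it, list its coordinate--value pairs, and mark each pair as belonging to an $\alpha_i$, starting a $\beta_i$, or continuing a $\beta_i$. So the total number $Q$ of pieces satisfies
\begin{equation}\label{eqn:count}
s^2Q\le s^2(S+1)(3mq+1)^{2t}\le q^{3t}.
\end{equation}

A piece with $M_\rho(Y)=0$ has $\rho\,u_ju_j^\top\equiv0$, and we call it \emph{null}. For any other piece $\rho$ of $u_j$, with pattern $\gamma$, write $M_\rho(Y)=RR^\top$ with $R$ of full column rank. Whenever $\rho(y)>0$, the vector $u_j(y)$ lies in the range of $R$. Hence
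\begin{equation}\label{eqn:normal}
\rho(y)\,u_j(y)u_j(y)^\top=R\,F_\rho(y)\,R^\top
\end{equation}
for unique positive semidefinite matrices $F_\rho(y)$. By~\eqref{eqn:spread} and~\eqref{eqn:flat}, for $\beta$ disjoint from $\gamma$,
\begin{equation}\label{eqn:F}
\sum_{y\in Y}F_\rho(y)=I,\qquad\sum_{y\in Y_\beta}F_\rho(y)\preceq q^{-|\beta|/2}I,\qquad\|F_\rho(y)\|\le\frac{q^{4t}}{|Y|}.
\end{equation}
For the piece of $u_0$ we take $R=1$ and $F_\lambda=\lambda$.

\paragraph{Step 2.} Choose the key $x$ uniformly at random.

\paragraph{Step 2(a).} Let $\rho$ be a non-null piece with pattern $\gamma$. Call a non-empty set $K\subseteq[m]$ disjoint from $\gamma$ \emph{biased} for $\rho$ if
\[
\Bigl\|\sum_yF_\rho(y)\chi_K^x(y)\Bigr\|>q^{-|K|/8}.
\]
This event depends only on $(x_i)_{i\in K}$. Call a piece \emph{damped} if it is null or has no biased set.

\begin{claim}\label{claim:biased}
A fixed set $K$ is biased for a fixed piece with probability at most $\theta^{|K|}$, where $\theta\triangleq q^{-7/2}$.
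\end{claim}

\begin{proof}
For $\beta\in\F_q^K$ let $F^\beta=\sum_{y\in Y_\beta}F_\rho(y)$. The $(e,e')$ entry of the matrix in question is
\[
P=\sum_{\beta}F^\beta_{ee'}\prod_{i\in K}\chi(x_i,\beta_i).
\]
This is a multilinear polynomial of degree $|K|$ in the signs $\chi(x_i,\cdot)$. By~\eqref{eqn:F}, the sum of the squares of its coefficients is at most $\sum_\beta F^\beta_{ee}F^\beta_{e'e'}\le q^{-|K|/2}$.

Each term of $P^{32}$ involves at most $32$ signs for each $i$. So $\E[P^{32}]$ is the same as for fully independent signs, and Theorem~\ref{thm:bonami} gives $\E[P^{32}]\le(31^{16}q^{-8})^{|K|}$. If $K$ is biased, then one of at most $s^2$ entries exceeds $q^{-|K|/8}/s$ in absolute value. By Markov's inequality, this has probability at most $s^{34}(31^{16}q^{-4})^{|K|}\le\theta^{|K|}$.
\end{proof}

\begin{claim}\label{claim:damped}
With probability at least $1-2q^{-3}$, for every $j\in\{0,\ldots,S\}$ the distribution $\lambda$ is a sum of damped pieces of $u_j$.
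\end{claim}

\begin{proof}
The piece of $u_0$ has a biased set with probability at most $\sum_{i\ge1}(m\theta)^i\le q^{-3}$.

For $j\ge1$, start from $\lambda=\sum_\alpha\rho_\alpha$. As long as a current piece $\rho\in\cP_\gamma^j(a,b)$ has a biased set $J$ with $|J|\le b$, replace it by its split along $J$. The process ends, since each split lowers $b$.

Suppose that a final piece $\rho\in\cP^j_\gamma(a,b)$ is not damped. Then it has a biased set $K$ with $|K|>b$. Moreover, it was reached by splits along sets $J_1,\ldots,J_l$ of total size $t-b$, each of which was biased for the piece being split. The name of $\rho$ determines these sets and these pieces. The sets $J_1,\ldots,J_l,K$ are pairwise disjoint, so for a fixed name and a fixed $K$ the $l+1$ events are independent. Summing over $K$, the probability for a fixed name is at most
\[
\theta^{t-b}\sum_{i>b}(m\theta)^i\le2(m\theta)^{t+1}\le q^{-3(t+1)}.
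\]
By~\eqref{eqn:count}, the union over all pieces has probability at most $q^{-3}$.
\end{proof}

\paragraph{Step 2(b).} Let $W\subseteq\R^Y$ be spanned by the functions $f\cdot\phi$, where $f$ is an entry of some $F_\rho$ and $\phi$ is a function that depends on at most $m-20t$ coordinates. This subspace does not depend on $x$. By~\eqref{eqn:count},
\[
\dim W\le q^{3t}\binom{m}{20t}q^{m-20t}\le q^{-16t}|Y|.
\]
Let $\sigma=\chi^x_{[m]}$, and let $v$ be the orthogonal projection of $\sigma$ onto $W$, for the standard inner product on $\R^Y$. The expectation $\E_x[\sigma(y)\sigma(y')]$ is $1$ if $y=y'$ and $0$ otherwise, so $\E_x\|v\|_2^2=\dim W$. By Markov's inequality, with probability at least $\frac34$,
\begin{equation}\label{eqn:v}
\|v\|_2^2\le4q^{-16t}|Y|.
\end{equation}
Fix a key for which both~\eqref{eqn:v} and the conclusion of Claim~\ref{claim:damped} hold. Define
\[
\kappa\triangleq1-\sigma v,\qquad\mu\triangleq\kappa\lambda .
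\]

\begin{claim}\label{claim:coeff}
Let $\rho$ be a non-null damped piece with pattern $\gamma$. For $K$ disjoint from $\gamma$ let $c_K=\sum_y\kappa(y)F_\rho(y)\chi_K^x(y)$. Then $c_K=0$ if $|K|\ge20t$. Moreover, $c_\emptyset\succeq\frac56I$, and $\|c_K\|\le(4m)^{-|K|}$ for every $K\neq\emptyset$.
\end{claim}

\begin{proof}
We have $\chi_K^x=\sigma\cdot\chi^x_{[m]\setminus K}$ and $\kappa\sigma=\sigma-v$. So every entry of $c_K$ has the form $\langle f\chi^x_{[m]\setminus K},\,\sigma-v\rangle$, where $f$ is an entry of $F_\rho$. If $|K|\ge20t$, the first function lies in $W$ and the second is orthogonal to $W$. Hence $c_K=0$.

Now let $|K|<20t$. By~\eqref{eqn:F}, Cauchy--Schwarz and~\eqref{eqn:v},
\[
\Bigl\|c_K-\sum_yF_\rho(y)\chi^x_K(y)\Bigr\|\le\frac{q^{4t}}{|Y|}\sum_y|v(y)|\le\frac{q^{4t}\,\|v\|_2}{\sqrt{|Y|}}\le2q^{-4t}.
\]
For $K=\emptyset$ this gives $\|c_\emptyset-I\|\le\frac16$. For $K\ne\emptyset$, since $\rho$ is damped,
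\[
\|c_K\|\le q^{-|K|/8}+2q^{-4t}\le2q^{-|K|/8}\le(4m)^{-|K|}.\qedhere
\]
\end{proof}

\paragraph{Step 2(c).} Let $\rho$, $\gamma$ and $c_K$ be as in Claim~\ref{claim:coeff}, and let $\Gamma$ be the set of coordinates of $\gamma$. Since $F_\rho$ is supported on $Y_\gamma$, Equation~\eqref{eqn:T} gives
\begin{equation}\label{eqn:factor}
T_x(\kappa F_\rho)(z)=\prod_{i\in\Gamma}\bigl(1+z_i\,\chi(x_i,\gamma_i)\bigr)\cdot\sum_{K\subseteq[m]\setminus\Gamma}c_Kz_K .
\end{equation}
The first factor is a non-negative $2t$-junta. For the second, the damping gives $\sum_{K\ne\emptyset}\|c_K\|\le\sum_{i\ge1}4^{-i}=\frac13$. Write
\begin{equation}\label{eqn:positive}
\sum_Kc_Kz_K-\frac12I=\Bigl(c_\emptyset-\frac12I-\sum_{K\ne\emptyset}\|c_K\|\,I\Bigr)+\sum_{0<|K|<20t}\bigl(\|c_K\|\,I+c_Kz_K\bigr).
\end{equation}
The first bracket is a constant positive semidefinite matrix, since $\frac56-\frac12-\frac13=0$. Each remaining term is positive semidefinite for every $z$, and depends on fewer than $20t$ coordinates. So~\eqref{eqn:positive} is a conical $20t$-junta, and by~\eqref{eqn:factor}, $T_x(\kappa F_\rho)$ is a conical $22t$-junta.

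For the piece of $u_0$, the left side of~\eqref{eqn:positive} is $T_x\mu-\frac12$. This proves the first item of the theorem.

For $j\in[S]$, write $\lambda$ as a sum of damped pieces of $u_j$. The null pieces contribute nothing to $T_x(\mu\,u_ju_j^\top)$. By~\eqref{eqn:normal}, each of the others contributes $R\,T_x(\kappa F_\rho)\,R^\top$, which is a conical $22t$-junta. This proves the second item.\qed

\begin{thebibliography}{99}

\bibitem{Ats26} A.~Atserias. Hard clique formulas for resolution. arXiv:2601.12503, 2026.

\bibitem{ABR21} A.~Atserias, I.~Bonacina, S.~F. de~Rezende, M.~Lauria, J.~Nordstr\"om, and A.~Razborov. Clique is hard on average for regular resolution. \emph{J. ACM}, 2021.

\bibitem{AL19} A.~Atserias and M.~Lauria. Circular (yet sound) proofs. In \emph{SAT}, 2019.

\bibitem{BGL13} O.~Beyersdorff, N.~Galesi, and M.~Lauria. Parameterized complexity of DPLL search procedures. \emph{ACM Trans. Comput. Logic}, 2013.

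\bibitem{BGLR12} O.~Beyersdorff, N.~Galesi, M.~Lauria, and A.~Razborov. Parameterized bounded-depth Frege is not optimal. \emph{ACM Trans. Comput. Theory}, 2012.

\bibitem{CLRS16} S.~O. Chan, J.~R. Lee, P.~Raghavendra, and D.~Steurer. Approximate constraint satisfaction requires large LP relaxations. \emph{J. ACM}, 2016.

\bibitem{DMR09} S.~Dantchev, B.~Martin, and M.~Rhodes. Tight rank lower bounds for the Sherali--Adams proof system. \emph{Theoret. Comput. Sci.}, 2009.

\bibitem{dREGJR26} S.~F. de~Rezende, D.~Engstr\"om, Y.~Ghannane, D.~A. Janett, and A.~Riazanov. Average-case hardness of binary-encoded clique in proof and communication complexity. In \emph{ICALP}, 2026. arXiv:2605.10941.

\bibitem{dRPR24} S.~F. de~Rezende, A.~Potechin, and K.~Risse. Clique is hard on average for Sherali--Adams with bounded coefficients. arXiv:2404.16722, 2024.

\bibitem{DKT21} I.~Diakonikolas, D.~Kane, and C.~Tzamos. Forster decomposition and learning halfspaces with noise. In \emph{NeurIPS}, 2021.

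\bibitem{FGLSS96} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM}, 1996.

\bibitem{For02} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. Syst. Sci.}, 2002.

\bibitem{GHJ22} M.~G\"o\"os, A.~Hollender, S.~Jain, G.~Maystre, W.~Pires, R.~Robere, and R.~Tao. Separations in proof complexity and TFNP. In \emph{FOCS}, 2022.

\bibitem{GLMWZ16} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.}, 2016.

\bibitem{Gri01} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 2001.

\bibitem{HK20} D.~Holden and Y.~T. Kalai. Non-signaling proofs with $O(\sqrt{\log n})$ provers are in PSPACE. In \emph{STOC}, 2020. Preprint on arXiv, October 2019.

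\bibitem{KMR17} P.~Kothari, R.~Meka, and P.~Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. In \emph{STOC}, 2017.

\bibitem{LPRT17} M.~Lauria, P.~Pudl\'ak, V.~R\"odl, and N.~Thapen. The complexity of proving that a graph is Ramsey. \emph{Combinatorica}, 2017.

\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{Pang19} S.~Pang. Large clique is hard on average for resolution. ECCC Report TR19-068, 2019.

\bibitem{PR17} T.~Pitassi and R.~Robere. Strongly exponential lower bounds for monotone computation. In \emph{STOC}, 2017.

\bibitem{Raz90} A.~Razborov. Applications of matrix methods to the theory of lower bounds in computational complexity. \emph{Combinatorica}, 1990.

\bibitem{Sch08} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

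\bibitem{SA90} H.~D. Sherali and W.~P. Adams. A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems. \emph{SIAM J. Discrete Math.}, 1990.

\end{thebibliography}

\end{document}
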